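\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\kF}{k_{\mathrm F}}
\newcommand{\Bel}{\mathrm{Bel}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cu}{C_{\mathrm u}}
\newcommand{\bq}{\mathbf q}
\newcommand{\lap}{\lessapprox}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
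\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Belyakov's Formula for the Ground State of the Dilute Fermi Gas\\ on All Mesoscopic Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a dilute gas of repulsively interacting spin-$1/2$ fermions in three dimensions, in the thermodynamic limit. We prove that the momentum distribution of the ground state is given by Belyakov's formula on every momentum scale that is a power of the density $\rho$, including at the Fermi surface. The error in $L^1$ is $\rho^{2-o(1)}$, and the exponent $2$ is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

The step of the momentum distribution at the Fermi surface is the signature of a Fermi liquid \cite{Mig57}, and the dilute gas is the standard model in which its height can be predicted. We study $N$ fermions of spin $1/2$ on a three-dimensional torus of side $L$, with Hamiltonian
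\begin{equation}
H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}V(x_i-x_j).
\end{equation}
The interaction is obtained by periodizing a potential $V_\infty\ge0$ of scattering length $a$. Let $\mathfrak h(N_\uparrow,N_\downarrow)$ be the space of states with $N_\sigma$ particles of spin $\sigma$, and $E_L(N_\uparrow,N_\downarrow)$ the lowest energy in this space. We first let $L\to\infty$ with $N_\sigma/L^3\to\rho_\sigma$, and then take $\rho=\rho_\uparrow+\rho_\downarrow$ small. The Fermi momenta are $\kF^\sigma=(6\pi^2\rho_\sigma)^{1/3}$, and $\kF$ is the larger of the two.

The ground state energy density was determined to order $a\rho^2$ in \cite{LSS05}, see also \cite{FGHP21}. The Huang--Yang term of order $a^2\rho^{7/3}$ was established in \cite{GHNS24,GHNS25}. For the momentum distribution, Belyakov \cite{Bel61} predicted a correction of order $(\kF a)^2$ to the step function of the free gas; his integral was correctly evaluated in \cite{SM80}. Benedikter, Giacomelli, Lauritsen and Lill \cite{BGLL26} verified this prediction for the trial state of \cite{GHNS24}. For a test function $g$ their error is $O(\rho^{16/9}\|g\|_\infty+\rho^{2-\kappa}\|g\|_2)$, which resolves balls of radius $\rho^{1/3+\alpha}$ with $\alpha<1/27$. They left the case of the ground state open. A result for trial states in the mean-field regime is in \cite{BL23}.

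Here we prove Belyakov's formula for the ground state. The error is $O(\rho^{2-\kappa}\|g\|_\infty)$, balls of radius $\rho^{1/3+\alpha}$ are resolved for every $\alpha>0$, and they may be centered on the Fermi surface. The Fermi surface is the main difficulty. The predicted density of excitations is of order $\rho^{5/3}$, and so many excitations can be created near the Fermi surface at an energy cost of order $\rho^3$, far below the Huang--Yang term. To reach all scales we have to control the system to all orders in $\rho$.

The proof compares the gas with a slightly gapped gas whose volume and inverse temperature are large powers of $1/\rho$. For the latter, we first sum the collisions at short distances by a cluster expansion for repulsive paths, in the tradition of \cite{Gin65,Pen67}. We then bound renormalized perturbation theory, organized by scales as in \cite{FT90,BG90}. In three dimensions the usual non-perturbative bounds are insufficient for this purpose, see \cite{DMR01,Loh15}. We use completely bounded norms instead, and obtain the correct power counting from a random partition of space-time. The remainder is controlled by a polynomial change of Grassmann variables. This is a fermionic, finite-order version of L\"uscher's trivializing maps \cite{Lus10}; operator norms for Grassmann fields and truncated flows were used before in \cite{ABDG20,DFG22}. The outcome is a zero-free region for the partition function. It fixes the Fermi radius, in agreement with Luttinger's theorem \cite{Lut60}, and yields an operator inequality that passes to the thermodynamic limit.

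\paragraph{Notation.} The letters $c,C$ stand for positive constants that do not depend on $L$ or $\rho$. We write $\av x=(1+|x|^2)^{1/2}$ for numbers and vectors, $[x]_+=\max(x,0)$, and $\Lambda^*=\frac{2\pi}L\mathbb Z^3$. Spin indices are omitted when they play no role.

\section{Main Result}

Let $n_{k,\sigma}$ be the occupation number of momentum $k$ and spin $\sigma$. Put $n^\exc_{k,\sigma}=1-n_{k,\sigma}$ for $|k|<\kF^\sigma$, and $n^\exc_{k,\sigma}=n_{k,\sigma}$ otherwise. Belyakov's prediction for the expectation of $n^\exc_{k,\sigma}$ is
\begin{equation}\label{eq:bel}
n^\Bel_\sigma(k)=\frac{a^2}{\pi^4}\int\frac{\dd k'\dd u}{(|k|^2+|k'|^2-|u|^2-|u'|^2)^2},\qquad u'=k+k'-u.
\end{equation}
Here $k,u$ carry spin $\sigma$ and $k',u'$ the opposite spin. The integral is over the set where $k,k'$ are outside and $u,u'$ inside their Fermi balls, or conversely. If $a>0$ and $\rho_\uparrow,\rho_\downarrow$ are comparable, then by \cite[Lemma A.2]{BGLL26}
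\begin{equation}\label{eq:belsize}
c\rho^{2/3}\av{k/\kF}^{-4}\le n^\Bel_\sigma(k)\le C\rho^{2/3}\av{k/\kF}^{-4}.
\end{equation}

\begin{theorem}[Main Result]\label{thm:main}
Let $0\ne V_\infty\in L^2(\R^3)$ be non-negative, radial and compactly supported, and let $\rho_\uparrow/\rho_\downarrow$ stay in a compact subset of $(0,\infty)$. For all $\kappa>0$ and $m\in\mathbb N$ there are $m',c,C>0$ such that the following holds for small $\rho$. Let $\Psi\in\mathfrak h(N_\uparrow,N_\downarrow)$ be normalized ground states, or any normalized states with
\begin{equation}\label{eq:low}
\limsup_{L\to\infty}L^{-3}\big(\av{\Psi,H_N\Psi}-E_L(N_\uparrow,N_\downarrow)\big)\le\rho^{m'}.
\end{equation}
Then the deviation $\Delta_\sigma(k)=|\av{\Psi,n^\exc_{k,\sigma}\Psi}-n^\Bel_\sigma(k)|$ satisfies
\begin{equation}\label{eq:main1}
\limsup_{L\to\infty}\frac1{L^3}\sum_{k\in\Lambda^*}\Big[\Delta_\sigma(k)-\frac{C\rho^{1-\kappa}}{\av{k/\kF}^3}\Big]_+\le C\rho^m
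\end{equation}
and
\begin{equation}\label{eq:main2}
c\rho^2\le\liminf_{L\to\infty}\frac1{L^3}\sum_{k\in\Lambda^*}\Delta_\sigma(k)\le\limsup_{L\to\infty}\frac1{L^3}\sum_{k\in\Lambda^*}\Delta_\sigma(k)\le C\rho^{2-\kappa}.
\end{equation}
\end{theorem}

The proof is completed in Section~\ref{sec:final}. For the observables of \cite{BGLL26} the theorem has the following consequence.

\begin{corollary}\label{cor:main}
Let $\kappa,A>0$, and let $\Psi$ be as in Theorem~\ref{thm:main} with $m\ge A+1$. For bounded, locally Riemann integrable $g$ put
\[
\mathcal D(g)=\limsup_{L\to\infty}\Big|\frac{(2\pi)^3}{L^3}\sum_{k\in\Lambda^*}g(k)\av{\Psi,n^\exc_{k,\sigma}\Psi}-\int g\,n^\Bel_\sigma\Big|.
\]
Then $\mathcal D(g)\le C\rho^{2-\kappa}\sup|g|$. Moreover, for every Jordan measurable set $B\subset\{|k|\le A\kF\}$ of volume $|B|\ge\rho^A$,
\[
\mathcal D(1_B)\le C\rho^{1/3-\kappa}\int_Bn^\Bel_\sigma .
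\]
\end{corollary}

\begin{remark}[Fermi Surface]
Let $\rho_\uparrow=\rho_\downarrow$ and fix any $\alpha>0$. Take for $B$ the two shells of width $\rho^\alpha\kF$ adjacent to the Fermi surface. With the explicit value of \eqref{eq:bel} from \cite{SM80}, the mean occupation in the ground state drops from the inner to the outer shell by
\[
1-\frac{4\log2}{\pi^2}(\kF a)^2+o\big((\kF a)^2\big).
\]
Thus Migdal's step has its predicted height on every power scale. We do not prove a true discontinuity, and pairing is expected to remove it on an exponentially small scale \cite{KL65}.
\end{remark}

\begin{remark}[Precision]
By \eqref{eq:main2} the exponent $2$ cannot be improved. We have not removed the loss $\rho^{-\kappa}$, and hard cores are not covered.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:main}}
The function $n^\Bel_\sigma$ is continuous off the Fermi surface and obeys \eqref{eq:belsize}, so the Riemann sums of $g\,n^\Bel_\sigma$ converge. The first claim therefore follows from \eqref{eq:main2}. By \eqref{eq:main1}, $\mathcal D(1_B)\le C\rho^{1-\kappa}|B|+C\rho^m\le C\rho^{1-\kappa}|B|$, while $\int_Bn^\Bel_\sigma\ge c\rho^{2/3}|B|$. \qed

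\section{Notation and Reference System}

\subsection{Units and Parameters}
Put $\lambda=\kF$ and measure lengths in units of $1/\kF$. The Fermi radii become $k_\sigma\in[c,1]$. The potential becomes $V=\lambda^{-2}V_\infty(\cdot/\lambda)$, with scattering length $a\lambda$ and
\begin{equation}\label{eq:V}
\|V\|_1\le C\lambda,\qquad\|V\|_2\le C\lambda^{-1/2},\qquad\supp V\subset\{|x|\le C\lambda\}.
\end{equation}
Let $J$ be the least integer with $2^{-J}\le\lambda^{1000(m+2)}$, and set
\[
\delta=2^{-J},\qquad P=\delta^{-1/100},\qquad\beta=\delta^{-2},\qquad\ell=\delta^{-3},\qquad\Omega=\delta^{-100}.
\]
We choose $m'$ such that the right side of \eqref{eq:low} is at most $\delta^2$ in the new units.

We write $X\lap Y$ if $X\le C_\kappa\lambda^{-\kappa}Y$ for every $\kappa>0$. The constants may depend on $m$ and on the fixed orders and degrees involved. In particular $J\lap1$. A quantity is \emph{negligible} if it is $O(\lambda^n)$ for every $n$.

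\subsection{The Reference System}
Let $\eps(k)=|k|^2-k_\sigma^2$. We open a gap by setting $\eps^\delta=\max(\eps,\delta)$ where $\eps\ge0$, and $\eps^\delta=\min(\eps,-\delta)$ elsewhere. On the Fock space over the torus of side $\ell$, let $\mathbb V$ be the second quantized interaction and
\[
K=\dG(\eps^\delta-\nu)+\mathbb V,\qquad Z(w,\nu)=\Tr e^{-\beta(K+\dG(w))}.
\]
Here $\nu=(\nu_\uparrow,\nu_\downarrow)$ shifts the chemical potentials. Let $\Pi$ be the projection onto momenta $|k|\le P$. Throughout, $w$ denotes a one-body operator, not necessarily self-adjoint, with
\[
w=\Pi w\Pi,\qquad\|w\|\le\delta^{3/2}.
\]
We write $Z_0(w)$ for the partition function at $V=0$, $\nu=0$, and $\av\cdot_\beta$ for the Gibbs state of $K$. Most of the paper is devoted to the following statement.

\begin{proposition}\label{pro:box}
For small $\lambda$ there is a real $\nu$ with $|\nu|\lap\lambda$ such that:
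\begin{enumerate}
\item[(a)] $Z(w,\nu)\ne0$ for all $w$;
\item[(b)] $\av{\cN_\sigma}_\beta$ differs by at most $1$ from the number $N^0_\sigma$ of $k\in\frac{2\pi}\ell\mathbb Z^3$ with $|k|<k_\sigma$;
\item[(c)] $|\av{n^\exc_k}_\beta-n^\Bel(k)|\lap\lambda^3\av k^{-3}$ whenever $|k|\le P$ and $|\eps(k)|\ge1/P$.
\end{enumerate}
\end{proposition}

\subsection{Fields and Covariances}
The Grassmann fields $(\psi,\bar\psi)$ live on $\T=(\R/\beta\mathbb Z)\times(\R/\ell\mathbb Z)^3$ and are antiperiodic in time. We write $q=(q_0,\bq)$ for frequency and momentum, $\int_q=|\T|^{-1}\sum_q$, and $d(q)=|iq_0+\eps(\bq)|$. Gaussian integration with covariance $\av{\psi\bar\psi}=C$ is denoted by $\int\mathrm d\mu_C$, and Gaussian convolution by $\mu_C*$.

Let $M=2e^{\Delta/2}$ and $h=\eps+M$, so that $h\ge\max(1,c|\bq|^2)$. We split the propagator $C_w=(\partial_t+\eps^\delta+w)^{-1}$ as
\begin{equation}\label{eq:split}
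C_w=\Cu+C',\qquad\Cu=(\partial_t+h)^{-1},\qquad C'=\Cu D,\qquad D=(M+\eps-\eps^\delta-w)C_w.
\end{equation}
Fix a smooth decreasing $\varphi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
\[
\Theta(q)=\varphi(|q_0|/\Omega)\varphi(|\bq|/P),\qquad E_j=2^{-j},\qquad\varphi_j=\varphi(d/E_j).
\]
Then $\Theta C'=\sum_{j=0}^JC_j$, where
\[
C_0=\Theta\Big(\frac{1-\varphi_1}{iq_0+\eps}-\Cu\Big),\qquad
C_j=\frac{\varphi_j-\varphi_{j+1}}{iq_0+\eps}\quad(0<j<J),\qquad
C_J=\Theta\Big(C_w-\frac{1-\varphi_J}{iq_0+\eps}\Big).
\]
Only $C_J$ depends on $w$ and on the gap.

A \emph{form} is a multilinear form whose kernel is a measure. We identify homogeneous Grassmann polynomials with antisymmetric forms, and forms on $\R^4$ with their periodizations. Let $|W|$ be the total variation of the kernel per unit volume. For a sum of forms $W_n$ of degree $n$, put $|W|_r=\sum_nr^n|W_n|$. A form has \emph{range} $R$ if $|W|\le\lambda^{-C}$ and, for each $\kappa>0$, the part of its kernel on configurations of diameter larger than $\lambda^{-\kappa}R$ is negligible. Integration by parts shows that $C_j$ and $\Cu^{-1}C_j$ have range $1/E_j$ for $j<J$, and so do their derivatives.

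\section{Preliminary Estimates}

\subsection{Estimate for Interacting Paths}
The kernel of $e^{-th}$ is the mass of a signed measure on Brownian paths with jumps of weight $-M$. The absolute value of this measure corresponds to the semigroup $e^{t(\Delta+k_\sigma^2+M)}$. A \emph{segment} is such a path in $\R^3$ with prescribed space-time endpoints. For finitely many segments, of durations $t_i$ and displacements $x_i$, consider a weight
\begin{equation}\label{eq:weight}
\mathcal W=\exp\Big(\sum_i\nu_{\sigma_i}t_i-\int\mathsf V(t)\dd t\Big).
\end{equation}
Here $\mathsf V(t)\ge0$ depends on $t$ and on the positions of the segments at time $t$. Time may also be read modulo $\beta$. Let $G_t$ be the heat kernel.

\begin{lemma}\label{lem:paths}
There is $c_1>0$ such that for complex $|\nu|\le c_1$ the path integral of $\mathcal W$ is bounded in absolute value by $\prod_i\bar G_{t_i}(x_i)$, where
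\[
\bar G_t(x)=C\,1_{t>0}\,e^{-ct}\big(G_t(x)+e^{-c|x|}\big).
\]
The constants do not depend on $\mathsf V$ or on the number of segments.
\end{lemma}

\begin{proof}
It suffices to treat $\nu=0$. Divide time into blocks of length $\tau$, a large fixed power of $2$, and cut the segments at the block boundaries. Fix the positions at the cuts, and fix the paths of all pieces that do not traverse a whole block. The remaining integral factorizes over blocks.

In a block with $n$ remaining pieces, it is the kernel of the evolution generated by $\sum_{i=1}^nh_i$ plus a non-negative time-dependent potential. Conjugate with $\exp(\sum b_i\cdot x_i)$, where $|b_i|\le c_0$ and $c_0$ is so small that $\Re h(\bq+ib_i)\ge1/2$. On the middle interval of length $\tau-2$, the $L^2$ norm of the evolution is at most $e^{-n(\tau-2)/2}$. On the first and last unit intervals we take absolute values and drop the potential. This bounds the $L^1\to L^2$ and $L^2\to L^\infty$ norms by $C^n$. Optimizing the $b_i$, the kernel is at most $\prod_iCe^{-\tau/2}e^{-c_0|x_i-x_i'|}$, with $C$ independent of $\tau$.

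Choose $\tau$ such that $Ce^{-\tau/2}\int e^{-c_0|x|/2}\dd x\le e^{-1}$. Each segment has at most two incomplete pieces, and each of them contributes at most $C_\tau(G_t(x)+e^{-|x|})$. Integration over the positions at the cuts gives the claim.
\end{proof}

By \eqref{eq:V}, $\|V*G_t\|_\infty\le C\min(\lambda t^{-3/2},\lambda^{-1/2}t^{-3/4})$. Hence
\begin{equation}\label{eq:kato}
\sup_t\|\bar G_t\|_1+\int\|\bar G_t\|_1\dd t+\int\|V*\bar G_t\|_\infty\dd t\le C.
\end{equation}
This remains true if $\bar G$ is multiplied by $e^{c'(t+|x|)}$ with small $c'>0$.

\subsection{Norms for Grassmann Polynomials}
For a Hilbert space $\mathfrak k$, let $c^*(f)$, $f\in\mathfrak k$, be the creation operators on its fermionic Fock space. We regard $\mathfrak k^{\otimes n}$ as a space of operators through
\[
f_1\otimes\dots\otimes f_n\mapsto c^*(f_1)\otimes\dots\otimes c^*(f_n).
\]
The completely bounded (cb) norm of a map between spaces of operators is the supremum of the norms of its entrywise extensions to matrices. It is submultiplicative under composition and under tensor products, and for a linear functional it equals the ordinary norm \cite{Pis03}.

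An $n$-linear form $W$ on a Hilbert space $\cH$ defines a map $\cH\to(\cH^*)^{\otimes(n-1)}$ for each choice of an input slot. We let $\|W\|$ be the largest cb norm of these $n$ maps. A Grassmann polynomial $F(\theta)$ in finitely many generators gets the norm $\|F\|_{\rm op}=\|F(\sqrt2c^*)\|$, which is submultiplicative.

\begin{lemma}\label{lem:cb}
\begin{enumerate}
\item[(a)] The cb norm of a map between Hilbert spaces equals its norm.
\item[(b)] For even $n$, the form $\sum_yf_1(y)\cdots f_n(y)$ on $\ell^2$ has norm at most $1$.
\item[(c)] Form a connected graph with at least one external leg from forms $W_v$ and bounded covariances $C_e:\cH^*\to\cH$. The resulting form has norm at most $\prod_v\|W_v\|\prod_e2\|C_e\|$.
\item[(d)] The standard Gaussian integral satisfies $|\int F\dd\mu_1|\le\|F\|_{\rm op}$. The polynomial defined by a tensor $t\in\mathfrak k^{\otimes n}$ has norm at most $(2n)^{n/2}\|t\|$.
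\end{enumerate}
\end{lemma}

\begin{proof}
A contraction $A$ is an isometry followed by an orthogonal projection. The isometry preserves the norm of every matrix of polynomials in the $c^*(f)$, and the projection acts by compression to a smaller Fock space. So the substitution $c^*(f)\mapsto c^*(Af)$ is completely contractive on polynomials. This gives (a).

For (b), let $b_y=(c_y^*)^{\otimes(n-1)}$. Since $n-1$ is odd, $b_y$ anticommutes with $b_{y'}$ and $b_{y'}^*$ for $y'\ne y$. Also $b_y^2=0$, and $\{b_y,b_y^*\}$ is a projection commuting with all $b_{y'}$. On each joint eigenspace of these projections, some $b_y$ vanish and the others satisfy the canonical anticommutation relations. Hence $c_y^*\mapsto b_y$ is completely contractive.

For (d), the Gaussian integral is the expectation of $F(\sqrt2c^*)$ in the unit vector obtained by applying $\prod_\alpha2^{-1/2}(1+c^*_\alpha c^*_{\bar\alpha})$ to the vacuum. The product runs over the pairs of conjugate generators. Next, the operator associated with $t$ differs by a fixed product of parity operators from the corresponding polynomial in the creation operators of $\mathfrak k^{\oplus n}$. Apply the summation map $\mathfrak k^{\oplus n}\to\mathfrak k$, which has norm $\sqrt n$.

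The same unit vector and (a) show that contraction with $C_e$ is a functional on $(\cH^*)^{\otimes2}$ of norm at most $2\|C_e\|$. For (c), choose a spanning tree rooted at the input leg. Compose the maps $W_v$ and $C_e$ along the tree, tensored with identities. Then apply the functionals of the remaining lines.
\end{proof}

\subsection{Change of Scale}
Fix a point $q^*$. It will be used to evaluate the two-point function, and all estimates are uniform in it. For $0\le j\le J$ let $\cH_j$ be the Hilbert space of fields with norm $\|f\|_j^2=\int_q|\hat f|^2/\omega_j$, summed over components, where
\[
\omega_j(q)=\frac{E_j}{(d(q)+E_j)^2}\,\frac{\av{q_0}}{\av{q_0/\Omega}\av\bq^4}+\sum_\pm\frac{(1+|q\pm q^*|/E_j)^{-5}}{\min(d(q^*),1)+E_j}.
\]
The norm of a form on $\cH_j$ is also denoted by $\|\cdot\|_j$. The weights satisfy
\begin{equation}\label{eq:w1}
\omega_j(q+q')\le C\av{q'/E_j}^C\omega_j(q),\qquad\omega_j\le\frac C{\min(d,1)+E_j},\qquad\int_q\omega_j\lap1.
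\end{equation}
In particular, point evaluations have norm $\lap1$ on $\cH_j$, so negligible kernels give forms of negligible norm. For $i\le j$ we have
\begin{equation}\label{eq:w2}
\omega_j\le\frac{E_i}{E_j}\omega_i,\qquad\omega_j\le C\omega_i\ \text{ on }\{d\ge E_i\},\qquad
E_i^{-4}\int_{q'}1_{|q'-q|\le E_i}\,\omega_j(q')\lap\frac{E_j}{E_i}\omega_i(q).
\end{equation}
The last bound holds because $\{d=0\}$ has codimension two: near this set, the integral of $E_j/(d+E_j)^2$ over a ball of radius $E_i$ is at most $CJE_jE_i^2$. The second term of $\omega_j$ even gains $(E_j/E_i)^3$.

The covariances factorize as
\begin{equation}\label{eq:fact}
C_j=\av d^{-1}\omega_j^{1/2}B_j\,\omega_j^{1/2},\qquad\|B_j\|_{L^2\to L^2}\le C.
\end{equation}
For $w=0$ this is read off from the symbols. The part of $C_J$ due to $w$ is an operator of norm at most $2\delta^{3/2}$ between two propagators of size $C/(d+\delta)$. It is diagonal in $q_0$ and supported in $|\bq|\le P$, so it contributes $O(\delta^{1/2}P^6)$ to $B_J$. By \eqref{eq:fact}, both $C_j$ and $\Cu^{-1}C_j$ are uniformly bounded from $\cH_j^*$ to $\cH_j$.

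Let $(\chi_y)_{y\in R\mathbb Z^4}$ be a partition of unity on $\T$ by translates of a smooth bump of size $R$, where $R$ is a power of $2$ and $1/E_i\le R\ll\beta$. Then, for every set $Y$ of indices and $j\ge i$,
\begin{gather}
\sum_y\|\chi_yf\|_i^2\le C\|f\|_i^2,\qquad\Big\|\sum_{y\in Y}\chi_yf\Big\|_i^2\le C\sum_{y\in Y}\|\chi_yf\|_i^2,\label{eq:loc1}\\
\|\chi_yf\|_i^2\lap(RE_i)^4\frac{E_j}{E_i}\|f\|_j^2.\label{eq:loc2}
\end{gather}
Indeed, the Fourier coefficients of $\sum_ye^{i\vartheta\cdot y}\chi_y$ decay rapidly on the scale $1/R$. By \eqref{eq:w1}, this function is a bounded multiplier on $\cH_i$ and on $\cH_i^*$. Averaging over $\vartheta$ gives the first bound. The second is dual to the first, applied on $\cH_i^*$ with slightly larger bumps. For \eqref{eq:loc2}, use \eqref{eq:w1}, \eqref{eq:w2} and
\[
|\hat\chi*\hat f|^2\le(|\hat\chi|*\omega_j)\,\big(|\hat\chi|*(|\hat f|^2/\omega_j)\big).
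\]

Put $\tilde\Theta(q)=\Theta(q/2)$. A form is \emph{band limited} if it only involves Fourier modes in $\supp\tilde\Theta$. There are at most $\lambda^{-C}$ such modes.

\begin{lemma}[Power Counting]\label{lem:scale}
\begin{enumerate}
\item[(a)] A translation invariant form of even degree satisfies $\|W\|_0\lap|W|$.
\end{enumerate}
Let now $i\le j$, and let $W$ be band limited and of range $1/E_i$. Up to negligible terms the following holds.
\begin{enumerate}
\item[(b)] If $W$ has degree $2n$, then $\|W\|_j\lap(E_j/E_i)^{n-2}\|W\|_i$.
\item[(c)] Let $W=\bar\psi\hat W\psi$ come from a spin diagonal form on $\R^4$, invariant under translations and spatial rotations. Let $\mathfrak m(W)$ be the value of $\hat W$ on $\{d=0\}$, one number for each spin. Then
\[
|\mathfrak m(W)|\lap E_i\|W\|_i,\qquad\|W-\bar\psi\,\mathfrak m(W)\tilde\Theta^2\psi\|_j\lap\|W\|_i.
\]
\end{enumerate}
\end{lemma}

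\begin{proof}
(a) The form is a superposition, of total weight $|W|$, of forms $\sum_y\prod_lf_l(y+x_l)$ with $y$ in the unit lattice. By \eqref{eq:w1} and \eqref{eq:loc1}, the map $f\mapsto(f(y+x))_y$ from $\cH_0$ to $\ell^2$ has norm $\lap1$. Apply Lemma~\ref{lem:cb}(a),(b).

(b) Take $R$ of order $\lambda^{-\kappa}/E_i$, and write $y'\sim y$ if $|y-y'|\le CR$. On the band limited subspace of $\cH_j$ define $T_y\ge0$ by
\[
\av{f,T_yf}=\sum_{y'\sim y}\|\chi_{y'}f\|_i^2.
\]
By \eqref{eq:w2}, \eqref{eq:loc1} and \eqref{eq:loc2},
\[
\Big\|\sum_yT_y\Big\|\le A:=CE_i/E_j,\qquad\|T_y\|\le b:=C\lambda^{-5\kappa}E_j/E_i.
\]
Give each $y$ one of $Q=\lceil A/b\rceil$ colors, independently and uniformly. The matrix Chernoff inequality \cite[Theorem 1.1]{Tro12} states that independent $N\times N$ matrices $0\le X_y\le b$ with $\|\sum\mathbb EX_y\|\le b$ satisfy $\mathbb P(\|\sum X_y\|\ge tb)\le N(e/t)^t$ for $t\ge e$. Hence there is a coloring with
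\[
\Big\|\sum_{y\in Y}T_y\Big\|\le Cb\log(1/\lambda)\qquad\text{for every color class }Y.
\]
Insert $\sum_Y\sum_{y\in Y}\chi_y=1$ in one slot of $W$. By the range assumption, in each other slot we may insert the sum of the $\chi_{y'}$ over the neighbors $y'$ of $Y$. By \eqref{eq:loc1}, each of these multipliers has squared norm $\lap b$ as a map into $\cH_i$. Thus $\|W\|_j\lap Qb^n\|W\|_i$, which is the claim since $\kappa$ is arbitrary.

(c) For a quadratic form, $\|W\|_i$ is comparable to $\sup_q\omega_i|\hat W|$. Up to a negligible error the kernel is unchanged by a smooth cutoff $\chi$ at distance $\lambda^{-\kappa}/E_i$. So the symbol on $\R^4$ is $\int_{q'}\hat\chi(q-q')\hat W(q')$. With \eqref{eq:w1} this gives $|\hat W|\lap E_i\|W\|_i$ and $|\nabla\hat W|\lap\|W\|_i$ on $\{d\le E_i\}$. There we obtain $|\hat W-\mathfrak m(W)|\lap d\,\|W\|_i$, and $d\,\omega_j\le C$. On $\{d\ge E_i\}$ use $\omega_j\le C\omega_i\le C/E_i$.
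\end{proof}

\section{Many-Body Analysis}

\subsection{Summation of the Collisions at Short Distances}\label{sec:uv}
Let $\cU_n(\nu)$ be the sum of all connected Feynman graphs on $\R^4$ with vertices $-V$ and $\nu$, propagator $\Cu$, $n$ incoming legs $\psi$ and $n$ outgoing legs $\bar\psi$. On $\R^4$ the propagator $\Cu$ is retarded, so such a graph consists of $n$ particle lines running forward in time. The sum is given a meaning in the next proof. The form $\cU_n(\nu)$ is invariant under translations and spatial rotations, conserves the spins, and is real for real $\nu$.

\begin{proposition}\label{pro:uv}
Let $|\nu|\le c_1$.
\begin{enumerate}
\item[(a)] $\cU_n$ is analytic in $\nu$, and $|\cU_n|\le C_n\lambda^{n-1}$, also after multiplying the kernel by $e^{c\,\mathrm{diam}}$. Under the absolute value of the kernel, the time of any incoming leg minus the time of any outgoing leg has a density at most $C_n\lambda^{n-1}$ on $(0,\infty)$.
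\item[(b)] There are $n_0=n_0(m)\ge3$ and a sum of forms $\mathcal R$ with $|\T|\,|\mathcal R|_{\lambda^{-1/4}}\le\lambda$ such that
\begin{equation}\label{eq:uv}
\frac{Z(w,\nu)}{Z_0(w)}=\int\mathrm d\mu_{\Theta C'}\exp\Big(\sum_{n=1}^{n_0}\cU_n(\nu;\bar\psi,\psi)+\mathcal R(\bar\psi,\Cu^{-1}\psi)\Big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We argue for bounded $V$. All estimates use only \eqref{eq:V}, so the identities extend to general $V$ by dominated convergence.

For bounded $V$ and lines of given durations, the sum over vertices converges absolutely, because the vertices can be ordered in time. We will mark some vertices of each graph and sum over the others. The marking rules are such that an unmarked vertex may be inserted freely on prescribed pairs of lines during prescribed time intervals. The sum over the unmarked vertices is then a weight \eqref{eq:weight}. By Lemma~\ref{lem:paths}, the result is bounded by the graph of marked vertices with propagator $\bar G$.

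\medskip\noindent\emph{Step 1: Proof of (a).}
Mark the first and last vertex of each line. Then go through the other vertices in the order of time, and mark those joining two lines that are not yet connected through marked vertices. We call these \emph{connecting vertices}. There are finitely many marked graphs.

In such a graph fix the time order, and repeatedly integrate out the earliest vertex, whose incoming legs are external. A $\nu$-vertex costs $C$. For a $V$-vertex, \eqref{eq:kato} gives the following costs.
\begin{itemize}
\item If it is the only vertex of its component, it costs $C\lambda$.
\item If it has one internal leg, it costs $C\lambda$, and one line disappears.
\item If its removal splits a component in two, it costs $C\lambda$, including the integral over their relative position.
\item Otherwise it costs at most $\sup_t\|\bar G_t\|_1\int\|V*\bar G_t\|_\infty\dd t\le C$.
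\end{itemize}
The product is $C_n\lambda^{n-1}$, and exponential weights do not change this. Now let $v$ be a vertex with an outgoing external leg, and let $v'$ be later. At some step, either $v$ and $v'$ are put into different components, or $v$ is removed from the component of $v'$ by the second rule. In both cases the relative time of $v$ and $v'$ involves the duration of a segment that is integrated freely. The first bound in \eqref{eq:kato} gives the bound on the density.

\medskip\noindent\emph{Step 2: A bound for all $n$.}
Consider the connected graphs on $\T$, and put $\psi=\Cu\eta$, so that every open line starts with a segment attached to $\eta$. There are now also closed lines, which wind around the time circle. Call the sum $\tilde\cU=\sum_{n\ge0}\tilde\cU_n(\bar\psi,\eta)$. This time mark only the last vertex of each open line, and then the connecting vertices.

Before the connecting vertices are added, each marked vertex has at most one outgoing segment. So each component has at most one cycle, and this cycle winds around the time circle. The connecting vertices create no further cycles. The marked graphs are therefore connected and planar. With $n$ open lines and $v\ge n-1$ vertices $V$ they have $O(v+n)$ edges, so there are at most $C^{v+n}$ of them.

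A cycle with $l$ segments has duration at least $\beta$. It yields a factor $e^{-c\beta}$ and contains a segment of duration at least $1/l$, which we bound by $Cl^{3/2}$. What remains is a tree, of weight at most $C^{v+n}\lambda^v$. A single closed line is $O(e^{-c\beta})$ as well. We conclude that
\begin{equation}\label{eq:alln}
|\tilde\cU_n|\le C^n\lambda^{n-1},
\end{equation}
and that the marked graphs with cycles, including all of $\tilde\cU_0$, carry an extra factor $e^{-c\beta}$.

The marked trees lift to $\R^4$. Their weight differs from the one on $\R^4$ by a factor $e^{-I}$, where $I\ge0$ is the interaction between different periodic images. The formula $e^{-I}-1=-I\int_0^1e^{-tI}\dd t$ inserts one more marked vertex, which closes a cycle around $\T$. For fixed $n$ this cycle has a segment of length at least $c\beta$. Hence $\tilde\cU_n(\bar\psi,\eta)-\cU_n(\bar\psi,\Cu\eta)$ is negligible for each fixed $n$.

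\medskip\noindent\emph{Step 3: An exact identity.}
A covariance $D$ has determinant bound $r$ if $|\det(\av{e_i,e_j'}D(x_i,x_j'))_{i,j\le n}|\le r^{2n}$ for all $n$, all points and all unit vectors $e_i,e_j'$. By \cite[Theorem 1.3]{PS08}, a sum of Gram kernels, each possibly multiplied by $1_{t>t'}$, has the sum of the Gram constants as a determinant bound.

Let $w$ be self-adjoint and $X=\eps^\delta+w$. Add a number $y$ to both $X$ and $h$, where either $\Re y>3$, or $\Re y>-1/\beta$ and $|\Im y|<1/\beta$. The bound \eqref{eq:alln} is unaffected. In $D$ write
\[
(\partial_t+y+X)^{-1}=(\partial_t+y+1)^{-1}+(1-X)(\partial_t+y+1)^{-1}(\partial_t+y+X)^{-1}.
\]
Up to phases, the first term is $1_{t>t'}$ times the positive definite kernel $e^{-(1+\Re y)|t-t'|}$, plus a bounded kernel of rank one. For the second term the frequency sum converges absolutely and is $O(\log\beta)$. The spatial parts are Gram kernels, because $(X+3)^{-1}\delta_x$ and $(X+3)^2(M+\eps-X)\delta_x$ are bounded in $L^2$. So $D$ has determinant bound $\lap1$. By \eqref{eq:alln}, the right side of
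\begin{equation}\label{eq:exact}
Z(w,\nu)/Z_0(w)=\int\mathrm d\mu_D(\eta,\bar\psi)\,e^{\tilde\cU(\bar\psi,\eta)}
\end{equation}
converges uniformly and is analytic in $y$.

For large $\Re y$ both sides are power series in $e^{-\beta y}$. On the left, the $N$-th coefficient is the sum of the Feynman graphs whose lines wind $N$ times around the time circle in total. At most $N$ lines are present at any time, so the graphs with $v$ vertices contribute at most $A^v/v!$ for some finite $A$, also after each propagator is split as in \eqref{eq:split}. Grouping them into components connected by $\Cu$ gives the $N$-th coefficient on the right. By analytic continuation, \eqref{eq:exact} holds at $y=0$. There the gap gives $\|(iq_0+X)^{-1}\|\le C/(|q_0|+\delta)$ for all $w$. So the determinant bound holds for all $w$, and \eqref{eq:exact} extends to them by analyticity.

\medskip\noindent\emph{Step 4: The cutoff.}
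By the same argument, $D^>=(1-\Theta)D$ has determinant bound $\lap1$. By Plancherel's theorem in time, the integral of $|D^>|$ over either variable is at most $\alpha=C|\T|\Omega^{-1/2}=C\delta^{39}$. Let $r=\lambda^{-1/4}$. The tree expansion for truncated fermionic expectations \cite{SW00,PS08} bounds the term of order $l$ in $\log\mu_{D^>}*e^{\tilde\cU}$, in the norm $|\cdot|_r$, by $(C\alpha)^{l-1}|\tilde\cU|_{4r}^l$. Since $|\tilde\cU|_{4r}\le C\lambda^{-1/2}$ and $|\T|=\delta^{-11}$, the terms with $l\ge2$ can be put into $\mathcal R$.

In the term $l=1$, the parts with $n>n_0$ can be put into $\mathcal R$ by \eqref{eq:alln}, if $n_0$ is large. For $n\le n_0$ we replace $\tilde\cU_n$ by $\cU_n$, using Step 2. A self-contraction of $\cU_n$ is then a kernel $(1-\Theta)C'$, which is uniformly $O(1/\Omega)$. These terms go into $\mathcal R$ too, and \eqref{eq:uv} follows.
\end{proof}

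\subsection{Perturbation Theory to All Orders}\label{sec:pert}
Fix an order $p_0\ge2$. For numbers $\nu_p$ to be chosen and a complex shift $s$, all with two spin components, put
\[
\nu(z)=sz+\sum_{p=1}^{p_0}\nu_pz^p,\qquad U^{(0)}=\sum_{n=1}^{n_0}z^{n-1}\,\cU_n\big(\nu(z);\tilde\Theta\bar\psi,\tilde\Theta\psi\big).
\]
The factors $\tilde\Theta$ have no effect on $\supp\Theta$. Define formal power series $U^{(j)}=\sum_{p\ge1}z^pU_p^{(j)}$ by
\[
U^{(j+1)}=\log\mu_{C_j}*e^{U^{(j)}},\qquad0\le j\le J.
\]
Each $U^{(j)}_p$ is a band limited polynomial of degree at most $2p+2$. Its norm is the sum of the norms of its non-constant homogeneous parts.

\begin{proposition}\label{pro:pert}
There are real $\nu_p$ with $|\nu_p|\lap\lambda^p$, independent of $w$, $s$ and $q^*$, such that for $p\le p_0$ and $j\le J$
\[
\|U_p^{(j)}\|_j\lap\lambda^p\quad\text{if }|s|\le\lambda E_j,\qquad\qquad\|U_p^{(J+1)}\|_J\lap\lambda^p\quad\text{if }|s|\le\lambda\delta.
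\]
\end{proposition}

\begin{proof}
Let $W^{(i)}_p$ be the non-constant part of $U_p^{(i+1)}-U_p^{(i)}$. Let $W_p^{(-1)}=U_p^{(0)}-\bar\psi\nu_p\tilde\Theta^2\psi$, which we treat as a term of scale $0$. For $i\ge0$, $W_p^{(i)}$ is a finite sum of connected graphs with lines $C_i$. Their vertices are parts of $U^{(i)}$ of lower order, or of the same order and of higher degree than the graph. In particular, no $W_p^{(i)}$ depends on $\nu_p$.

For $i<J$ the same graphs define forms on $\R^4$. These are invariant under translations and spatial rotations, have range $1/E_i$, and agree with $W_p^{(i)}$ up to negligible terms. We apply $\mathfrak m$ to their quadratic parts and define recursively
\[
\nu_p=-\sum_{i=-1}^{J-1}\mathfrak m(W_p^{(i)})\big|_{s=0}.
\]
These numbers are real because the kernels are real and rotation invariant.

We use induction on $p$ and, for fixed $p$, downward induction on the degree. The induction hypothesis and Lemma~\ref{lem:cb}(c) give $\|W_p^{(i)}\|_i\lap\lambda^p$ for $|s|\le\lambda E_i$, in the degree under consideration. For $i=-1$ use Lemma~\ref{lem:scale}(a), Proposition~\ref{pro:uv}(a) and Cauchy's estimates in $\nu$ instead.

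In degree at least four, we sum Lemma~\ref{lem:scale}(b) over $i<j$. In degree two, Lemma~\ref{lem:scale}(c) gives $|\mathfrak m(W_p^{(i)})|\lap\lambda^pE_i$, hence $|\nu_p|\lap\lambda^p$. It also bounds all of $U^{(j)}_p$ except for a multiple of $\bar\psi\tilde\Theta^2\psi$, with coefficient
\[
\sum_{i<j}\Big(\mathfrak m(W_p^{(i)})-\mathfrak m(W_p^{(i)})\big|_{s=0}\Big)-\sum_{j\le i<J}\mathfrak m(W_p^{(i)})\big|_{s=0}.
\]
By the Schwarz lemma in $s$, each term of the first sum is $\lap\lambda^{p-1}|s|\le\lambda^pE_j$. The second sum is $\lap\lambda^pE_j$ too. Since $\omega_j\le C/E_j$, the induction closes. Adding $W_p^{(J)}$ to $U_p^{(J)}$ gives the last claim.
\end{proof}

From now on $\nu=\sum_{p\le p_0}\nu_p$.

\subsection{Estimate of the Remainder}\label{sec:rem}

\begin{proposition}\label{pro:rem}
If $p_0=p_0(m)$ is large enough, then for all $w$ and $|s|\le\delta^{3/2}$
\begin{equation}\label{eq:rem}
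\frac{Z(w,\nu+s)}{Z_0(w)}=\exp\Big(\sum_{p=1}^{p_0}U_p^{(J+1)}(0)\Big)\big(1+O(\lambda)\big).
\end{equation}
Moreover, consider the expectation of a fixed number of fields, at arbitrary points, in the normalized formal measure $e^{U^{(0)}}\mathrm d\mu_{\Theta C'}$. Its coefficient of order $p\le p_0$ is $\lap\lambda^p$.
\end{proposition}

\begin{proof}
For each $j$ take standard Grassmann variables $\theta_j=(\theta_j^-,\theta_j^+)$, indexed by the modes in $\supp\Theta$. Write $e^{-I(\theta_j)}$ for their Gaussian density and $\mathsf J$ for their covariance matrix. By \eqref{eq:fact}, the field
\[
\zeta_j=\mathsf A_j\theta_j:=\big(\av d^{-1}\omega_j^{1/2}B_j\theta_j^-,\ \theta_j^+\omega_j^{1/2}\big)
\]
has covariance $C_j$, and $\mathsf A_j$ is uniformly bounded as a map into $\cH_j$. In this proof, exponents $C$ in $\lambda^{-C}$ do not depend on $p_0$. The total number of variables is at most $\lambda^{-C}$.

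\medskip\noindent\emph{Step 1: A formal change of variables.}
Let $\phi$ be an external field. We construct an even formal series $F_j(\zeta_j,\phi)=\sum_{p\ge1}z^pF_{j,p}$ such that $X_j=\mathsf J\,\partial F_j/\partial\theta_j$ and $Y_j=\partial X_j/\partial\theta_j$ satisfy
\begin{equation}\label{eq:transport}
U^{(j)}\big(\phi+\mathsf A_j(\theta_j+X_j)\big)+\mathcal J_j=U^{(j+1)}(\phi),\qquad\mathcal J_j:=I(\theta_j)-I(\theta_j+X_j)-\Tr\log(1+Y_j).
\end{equation}
At order $p$, the left side equals $\pm\mathsf NF_{j,p}+G_p$, where $G_p$ involves $F_j$ only at lower orders. Here $\mathsf N$ is the Ornstein--Uhlenbeck operator, which multiplies Wick monomials of degree $n$ in $\theta_j$ by $n$. Take $F_{j,p}=\mp\mathsf N^{-1}(G_p-\int G_p\dd\mu_{C_j})$. Then the left side does not depend on $\theta_j$. It equals $U^{(j+1)}(\phi)$ by Berezin's formula
\begin{equation}\label{eq:berezin}
\int\mathrm d\theta\,f(\theta)=\int\mathrm d\theta\,f(\theta+X)\det(1+\partial X/\partial\theta)^{-1}.
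\end{equation}

Each term of $G_p$ is a connected graph with lines $C_j$, whose vertices come from $U^{(j)}$ and from lower orders of $F_j$. The operator $\mathsf N^{-1}$ only adds self-contractions and numerical factors. By Lemma~\ref{lem:cb}(c) and Proposition~\ref{pro:pert}, $F_{j,p}$ is therefore a finite sum of forms with $\|\cdot\|_j\lap\lambda^p$, each slot containing $\zeta_j$ or $\phi$, plus an irrelevant constant. For $j<J$ these forms have range $1/E_j$.

Starting from $j=J$, define $\Phi_j=\mathsf A_j(\theta_j+X_j)$, with $\phi=\sum_{i>j}\Phi_i$ substituted in $X_j$. Put $\Phi=\sum_j\Phi_j$. Summing \eqref{eq:transport} over $j$ gives
\begin{equation}\label{eq:tele}
U^{(0)}(\Phi)+\sum_j\mathcal J_j=U^{(J+1)}(0).
\end{equation}

\medskip\noindent\emph{Step 2: Bounds on the coefficients.}
Let $\mathfrak k$ be the Hilbert space spanned by the generators. A field that is a polynomial in $\theta$ is represented by maps $\cH_j^*\to\mathfrak k^{\otimes n}$, and we measure it by the sum of their cb norms. For $j<J$ let $[f]_j$ be the supremum over $y$ of this norm of $\chi_yf$, with the partition of size $1/E_j$. For $j=J$ we use no cutoff. By \eqref{eq:loc2}, $[f]_i\lap[f]_j$ for $i\le j$. We claim that the coefficients of $\Phi_j$ satisfy
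\begin{equation}\label{eq:Phi}
[\Phi_{j,p}]_j\lap\lambda^p\qquad(0\le p\le p_0).
\end{equation}
For $p=0$ this is the boundedness of $\mathsf A_j$. For $p\ge1$, $\Phi_{j,p}$ is a sum of $\lap1$ terms $C_j\partial_\zeta F_{j,p'}$ with $p'\ge1$, evaluated on $\zeta_j$ and on lower coefficients of the $\Phi_i$ with $i>j$. For $j<J$ insert the partition of unity in every slot. Up to negligible terms, only bumps within distance $\lambda^{-\kappa}/E_j$ of $y$ contribute. Composition of cb maps then proves \eqref{eq:Phi} by induction on $p$.

By \eqref{eq:fact}, the same bound holds when $\Cu^{-1}$ is applied to the $\psi$-component. Lemma~\ref{lem:cb}(d) now gives
\begin{equation}\label{eq:point}
\|\Phi_p(x)\|_{\rm op}+\|(\Cu^{-1}\Phi_p^\psi)(x)\|_{\rm op}\lap\lambda^p.
\end{equation}
The formal expectation of a polynomial $O$ is the Gaussian integral of $O(\Phi)$, so this proves the second claim of the proposition.

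A component of $X_{j,p}$, or a matrix entry of a product $Y_{j,p_1}\cdots Y_{j,p_l}$ of total order $p$, is again a sum of connected graphs at scale $j$. One or two legs carry bounded vectors of $\cH_j$, and the others carry the fields just estimated. We localize as before and sum over the at most $|\T|$ positions of one bump. This gives the bound $\lap|\T|\lambda^p$ in $\|\cdot\|_{\rm op}$, with a single factor $|\T|$ for every $p$ and $l$.

\medskip\noindent\emph{Step 3: The exact change of variables.}
Truncate each $X_j$ at order $p_0$, and define $Y_j,\Phi,\mathcal J_j$ from the truncated $X_j$. Let $z$ be a complex number with $|z|\le\lambda^{-1/2}$. In the row sum norm, Step 2 gives $\|Y_j^l\|\le\lambda^{-C+l/3}$ for each fixed $l$ and small $\lambda$. So $\|Y_j^{l_0}\|\le1/2$ for some $l_0$ independent of $p_0$. Hence $1+Y_j$ is invertible, and the series for $\Tr\log(1+Y_j)$ converges and has norm at most $\lambda^{-C}$.

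The left side of \eqref{eq:tele} is now an analytic function on $|z|\le\lambda^{-1/2}$ with values in the Grassmann algebra. By Step 2 and Proposition~\ref{pro:uv}(a), its norm is at most $\lambda^{-C}$. Its Taylor coefficients up to order $p_0$ are the scalars $U_p^{(J+1)}(0)$. By Cauchy's estimates, its value at $z=1$ differs from their sum by at most $2\lambda^{p_0/2-C}$. We fix $p_0$ such that this is at most $\lambda$. By \eqref{eq:point}, the term $\mathcal R$ evaluated on $\Phi$ also has norm at most $\lambda$.

Apply \eqref{eq:berezin} at $z=1$ to the finite-dimensional integral \eqref{eq:uv}. The Jacobian matrix is block triangular, with invertible diagonal blocks $1+Y_j$. We obtain $\exp(\sum_pU_p^{(J+1)}(0))$ times the Gaussian integral of $e^F$ with $\|F\|_{\rm op}\le2\lambda$. Lemma~\ref{lem:cb}(d) concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:box}}

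\paragraph{Part (a).} Because of the gap, $Z_0(w)=\det(1+e^{-\beta(\eps^\delta+w)})\ne0$. Now use \eqref{eq:rem}.

\paragraph{Part (b).} Sections~\ref{sec:uv}--\ref{sec:rem} apply uniformly to the potentials $\vartheta V$ with $0\le\vartheta\le1$. The resulting $\nu$ is continuous in $\vartheta$ by dominated convergence, and it vanishes at $\vartheta=0$. Let $K_\vartheta$ be the corresponding Hamiltonian and
\[
\mathcal Z_\vartheta(s)=\Tr e^{-\beta(K_\vartheta-s\cN_\sigma)}.
\]
This function has period $2\pi i/\beta$, and by \eqref{eq:rem} it has no zeros in $|s|\le\delta^{3/2}$. Note that $\beta\delta^{3/2}=\delta^{-1/2}$ is large. The winding number of $\mathcal Z_\vartheta$ along one period of the imaginary axis is thus independent of $\vartheta$. At $\vartheta=0$ it equals $N_\sigma^0$.

Hence the periodic analytic function $\beta^{-1}\partial_s\log\mathcal Z_1$ has mean $N_\sigma^0$. Since $\mathcal Z_1(0)\ge1$ and $|\mathcal Z_1|\le e^{C\beta\ell^3}$, the Borel--Carath\'eodory inequality bounds this function by $\lambda^{-C}$ on $|\Re s|\le\delta^{3/2}/4$. Its non-constant Fourier modes are therefore negligible at $s=0$, where its value is $\av{\cN_\sigma}_\beta$.

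\paragraph{Part (c).} Let $\bar\psi S_p\psi$ be the quadratic part of $U_p^{(J+1)}$ at $w=0$, $s=0$. We only evaluate $S_p$ on $\supp\Theta$, so we may omit the factors $\tilde\Theta$. Proposition~\ref{pro:pert} with $q^*=q$ gives
\begin{equation}\label{eq:Sp}
|S_p(q)|\lap\lambda^p\big(\min(d(q),1)+\delta\big).
\end{equation}
Take the logarithm of \eqref{eq:rem} and differentiate at $w=0$ in the direction of the projection onto the mode $(k,\sigma)$. By Cauchy's estimate the error term contributes $O(\delta^{-3/2})$. After division by $-\beta$ we find, with $q=(q_0,k)$,
\begin{equation}\label{eq:nk}
\av{n_k}_\beta=1_{\eps(k)<0}+\sum_{p=1}^{p_0}\cL_k[S_p]+O(\delta^{1/2}),\qquad\cL_k[S]:=-\frac1\beta\sum_{q_0}\frac{\Theta(q)S(q)}{(iq_0+\eps(k))^2}.
\end{equation}
The terms $p=1,2$ are evaluated in Lemma~\ref{lem:second}. It remains to show that $|\cL_k[S_p]|\lap\lambda^p\av k^{-4}$. For $|k|\le2$ this follows from \eqref{eq:Sp}.

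For larger $k$ we use the time representation. Let $S$ be a quadratic form of range $1$, and let $\pi$ be the distribution of the incoming minus the outgoing time under the absolute value of its kernel. Then, up to negligible terms,
\begin{equation}\label{eq:time}
|\cL_k[S]|\le\int_{t\eps(k)>0}|t|\,e^{-|t\eps(k)|}\,\pi(\mathrm dt)+C|S|/\Omega.
\end{equation}
Differentiating $U^{(J+1)}$ twice gives $S_p=S_p'+S_p''$. Here $S'$ is the formal expectation of the second derivative of $U^{(0)}$, and $S''$ is that of the product of two first derivatives. By Propositions~\ref{pro:uv}(a) and~\ref{pro:rem}, $S_p'$ has range $1$ and $|S'_p|\lap\lambda^p$, and its $\pi$ has density $\lap\lambda^p$ on $(0,\infty)$. So \eqref{eq:time} gives the required bound for $S_p'$.

For $S_p''$ we claim that $|S_p''(q)|\lap\lambda^p/\av{q_0}$, which suffices. For bounded $q_0$ this follows from \eqref{eq:Sp} and the bound on $S_p'$. Otherwise put $\Omega'=|q_0|/(5n_0)\ge4$, and multiply the covariance at frequency $q_0'$ by
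\[
\varphi(|q_0'|/\Omega')+t\big(1-\varphi(|q_0'|/\Omega')\big),\qquad|t|\le\Omega'.
\]
Thanks to the factor $\av d^{-1}$ in \eqref{eq:fact}, the $C_j$ and $\mathsf A_j$ keep their bounds, and the $C_j$ keep their ranges and symmetries. So Proposition~\ref{pro:pert}, with complex $\nu_p$, and the second claim of Proposition~\ref{pro:rem} remain valid. Thus $S_p''(q)$ is a polynomial in $t$ that is $\lap\lambda^p$ for $|t|\le\Omega'$. It vanishes at $t=0$, since a first derivative of $U^{(0)}$ then contains fewer than $2n_0$ fields, each of frequency at most $2\Omega'$. The Schwarz lemma at $t=1$ proves the claim. \qed

\subsection{Proof of the Main Theorem}\label{sec:final}

\subsubsection{An Operator Inequality}
Let $f=-\beta^{-1}\log Z(0,\nu)$, so that $K\ge f$ and $-C\ell^3\le f\le0$. Let $\gamma_\beta$ be the one-particle density matrix of the Gibbs state, and let $\mathfrak n$ be the rank of $\Pi$, which is of order $P^3\ell^3$.

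For self-adjoint $A=\Pi A\Pi$ with $\|A\|\le1$, the function $f(t)=-\beta^{-1}\log Z(tA,\nu)$ is analytic in $|t|\le\delta^{3/2}$ by Proposition~\ref{pro:box}(a). Since $|\Tr e^X|\le\Tr e^{\Re X}$, we have $\Re(f-f(t))\le\mathfrak n|t|$. Carath\'eodory's bound on Taylor coefficients gives, for real $|t|\le\delta^{3/2}/2$,
\[
K+t\,\dG(A)\ge f(t)\ge f+t\Tr A\gamma_\beta-4\mathfrak n\,\delta^{-3/2}t^2.
\]
With $t=-\delta^{7/4}$ this becomes
\begin{equation}\label{eq:op}
\dG(A)-\Tr A\gamma_\beta\le\mathcal E:=\delta^{-7/4}(K-f)+4\mathfrak n\,\delta^{1/4}.
\end{equation}

\subsubsection{Localization of the Energy}
Put $\mu_\sigma=k_\sigma^2+\nu_\sigma$ and $b=1/\delta$. On the torus of side $\ell$, the operator $K$ differs from $H-\sum_\sigma\mu_\sigma\cN_\sigma$ by at most $C\delta^2\ell^3$ in norm. We use that the energy density $e(\rho_\uparrow,\rho_\downarrow)=\lim L^{-3}E_L$ exists and is convex \cite{Rue69,Rob71}. By the free trial state it is locally bounded, uniformly in $\lambda$. It is therefore uniformly Lipschitz near our densities. We claim that
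\begin{equation}\label{eq:upper}
e(\rho_\uparrow,\rho_\downarrow)-\sum_\sigma\mu_\sigma\rho_\sigma\le f/\ell^3+C\delta^2.
\end{equation}
By the Gibbs principle at temperature $1$, the entropy of $\av\cdot_\beta$ is at most $\av K_\beta+C\ell^3$. Hence $\av K_\beta\le f+C\ell^3/\beta$. Following \cite{Rob71}, choose a real $\chi$, supported in a cube of side $\ell+2b$, with $\sum_{n\in\mathbb Z^3}\chi(\cdot+\ell n)^2=1$ and $|\nabla\chi|\le C/b$. Multiplication by $\chi$ maps periodic functions isometrically into $L^2(\R^3)$. It raises the kinetic energy by at most $Cb^{-2}$ per particle and, as $V\ge0$, it does not raise the interaction energy. Tile space with copies of the resulting state at spacing $\ell+3b$. By Proposition~\ref{pro:box}(b), the densities are $\rho_\sigma+O(\delta^2)$. Convexity and the Lipschitz bound give \eqref{eq:upper}.

Next, for large $L$, divide the large torus into equal cubes $B$ with side in $[\ell-4b,\ell-3b]$. Choose real $\chi_B$ with $\sum_B\chi_B^2=1$ and $\sum_B|\nabla\chi_B|^2\le Cb^{-2}$, each supported in a cube of side $\ell-b$. Regard this cube as a subset of its own torus of side $\ell$. The isometry $\mathcal I\phi=(\chi_B\phi)_B$ turns $\Psi$ into a state of the union of these tori, with one-particle density matrix $\Gamma=\mathcal I\gamma_\Psi\mathcal I^*$. Again the kinetic energy rises by at most $Cb^{-2}$ per particle, and the interaction energy does not rise. There are $(L/\ell)^3(1+O(\delta^2))$ boxes. So \eqref{eq:low} and \eqref{eq:upper} imply, for large $L$,
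\begin{equation}\label{eq:sumE}
\sum_B\av{K_B-f}\le C\delta^2L^3,\qquad\sum_B\av{\mathcal E_B}\le CP^3\delta^{1/4}L^3.
\end{equation}

\subsubsection{The One-Particle Density Matrix}
Let $\Gamma_0=\bigoplus_B\Pi\gamma_\beta$. We show that
\begin{equation}\label{eq:HS}
\|\Gamma-\Gamma_0\|_{\rm HS}^2\le CP^{-2}L^3.
\end{equation}
The blocks involving $1-\Pi$ contribute at most $2\Tr(1-\Pi)\Gamma\le CP^{-2}L^3$, by the bound on the kinetic energy. The other blocks have operator norm at most $1$, so it suffices to estimate their trace norms. For the diagonal blocks, \eqref{eq:op} gives $\|\Pi\Gamma_{BB}\Pi-\Pi\gamma_\beta\|_1\le\av{\mathcal E_B}$.

Let $t_B$ be the trace norm of the block between the range of $\Pi$ in $B$ and all other boxes. By the singular value decomposition, $t_B=\av{\sum_{i\le\mathfrak n}a_i^*b_i}$, with orthonormal modes $a_i$ in $B$ and $b_i$ outside $B$. The Cauchy--Schwarz inequality gives
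\[
t_B^2\le\mathfrak n+2\sum_{i<j}\big\langle\Re(a_i^*a_j)\Re(b_ib_j^*)-\Im(a_i^*a_j)\Im(b_ib_j^*)\big\rangle.
\]
Split the set of pairs $\{i,j\}$ into at most $\mathfrak n$ families of disjoint pairs. Within a family, the operators $\Re(b_ib_j^*)$ have norm $1/2$ and commute with each other and with the even operators of $B$. We can thus treat them as numbers and apply \eqref{eq:op}. The same holds for the imaginary parts. Summing over the families,
\[
t_B^2\le\mathfrak n+\mathfrak n\av{\mathcal E_B}+\sum_{i\ne j}|(\gamma_\beta)_{ij}|\le\mathfrak n\av{\mathcal E_B}+2\mathfrak n^{3/2}.
\]
With \eqref{eq:sumE} we get $\sum_Bt_B\le CP^3\delta^{1/8}L^3$. This proves \eqref{eq:HS}.

\subsubsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e_k$ be the plane waves of the large torus and $\tilde n(k)=\av{\mathcal Ie_k,\Gamma_0\mathcal Ie_k}$. By \eqref{eq:HS} and the Cauchy--Schwarz inequality,
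\[
\sum_{|k|\le P^{1/3}}|\av{\Psi,n_k\Psi}-\tilde n(k)|\le CP^{-1/2}L^3.
\]
The number $\tilde n(k)$ is an average of $1_{|\tilde k|\le P}\av{n_{\tilde k}}_\beta$ over $\tilde k\in\frac{2\pi}\ell\mathbb Z^3$. The mean of $|\tilde k-k|^2$ in this average is $\sum_B\|e_k\nabla\chi_B\|^2\le C\delta^2$. So the momenta with $|\tilde k-k|>\delta^{1/2}$ have total weight at most $C\delta$.

Where $|\eps|\ge1/P$, the function $n^\Bel$ is locally Lipschitz with constant $CP^3$. Indeed, the energy difference in \eqref{eq:bel} is at least $1/P$ in modulus. Moreover, if $k'$ (for $k$ outside) or $u'$ (for $k$ inside) is taken as the dependent variable, a shift of $k$ by $v$ changes the domain by a set of measure $O(|v|)$.

Proposition~\ref{pro:box}(c) therefore applies to $\tilde n(k)$ for $|k|\le P^{1/3}$ and $|\eps(k)|\ge2/P$. The shell $|\eps|<2/P$ contains at most $CL^3/P$ momenta. The momenta $|k|>P^{1/3}$ contribute at most $CP^{-1/3}L^3$ to $\sum_k\Delta_\sigma(k)$, by \eqref{eq:belsize} and the bound on the kinetic energy. Altogether,
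\[
\sum_k\big[\Delta_\sigma(k)-C_\kappa\lambda^{3-\kappa}\av k^{-3}1_{|k|\le P^{1/3}}\big]_+\le CP^{-1/3}L^3\le C\lambda^{3(m+2)}L^3.
\]
In the original units this gives \eqref{eq:main1} and the upper bound in \eqref{eq:main2}.

For the lower bound, comparison with the free ground state gives $\sum_k|\eps(k)|\av{\Psi,n_k^\exc\Psi}\le C\lambda L^3$. So at most $C\lambda^3A^{-2}L^3$ particles have momentum $|k|>A/\lambda$. By \eqref{eq:belsize}, the sum of $n^\Bel$ over these momenta is at least $c\lambda^3A^{-1}L^3$. For a large constant $A$ we obtain $\sum_k\Delta_\sigma(k)\ge c\lambda^3L^3$.
\end{proof}

\appendix
\section{Evaluation of the First Two Orders}

Let $g_0=8\pi a\lambda$. The form $-\cU_2(0)$ is the sum of the ladder graphs. Let $Q$ be the total frequency and momentum of the two particles, and $\xi,\xi'$ their relative momenta. With $v=V^{1/2}$, the symbol of the ladder is
\[
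T=\big\langle ve^{i\xi'\cdot x},(1+vR_Qv)^{-1}ve^{i\xi\cdot x}\big\rangle,\qquad R_Q(u)=\frac1{iQ_0+h(\mathbf Q/2+u)+h(\mathbf Q/2-u)}.
\]
Let $\mathcal K_Q(x)$ be the kernel of $R_Q(u)-(2|u|^2)^{-1}$, and put $\Xi=1+|Q_0|^{1/2}+|\mathbf Q|+|\xi|+|\xi'|$.

\begin{lemma}\label{lem:T}
For $0<\kappa<1$,
\[
|T|\le C\lambda,\qquad|T-g_0|\le C\lambda^2\Xi,\qquad|T-g_0+g_0^2\mathcal K_Q(0)|\le C_\kappa\lambda^{3-\kappa}\Xi^{2-\kappa}.
\]
\end{lemma}

\begin{proof}
Since $\Re R_Q\ge0$, the inverse has norm at most $1$. This gives the first bound. With $\Xi_0=1+|Q_0|^{1/2}+|\mathbf Q|$, the symbol of $\mathcal K_Q$ is bounded by $C\Xi_0^2|u|^{-2}(|u|^2+\Xi_0^2)^{-1}$. Hence $|\mathcal K_Q(x)|\le C\Xi$ and $|\mathcal K_Q(x)-\mathcal K_Q(0)|\le C_\kappa|x|^{1-\kappa}\Xi^{2-\kappa}$. For $\lambda\Xi\ge1$ the claims now follow.

For $\lambda\Xi\le1$, expand to first order in $v\mathcal K_Qv$, $\xi\cdot x$ and $\xi'\cdot x$, which are all $O(\lambda\Xi)$. The remainder is $O(\lambda^3\Xi^2)$. We have $(1+v(-2\Delta)^{-1}v)^{-1}v=vf_0$, where $f_0$ is the zero-energy scattering solution and $\int Vf_0=g_0$. The terms linear in $\xi,\xi'$ vanish by parity, and the remaining first order term is $-\av{Vf_0,\mathcal K_QVf_0}$.
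\end{proof}

Call a form \emph{causal} if no incoming leg is later than an outgoing leg. The form $\cU_2$ is causal.

\begin{lemma}\label{lem:three}
Apart from the factors $\tilde\Theta$, the coefficient $U_2^{(0)}$ is the sum of three terms: $\bar\psi\nu_2\psi$, two copies of $U_1^{(0)}$ joined by one line $\Cu$, and a causal form whose exponentially weighted total variation is $\lap\lambda^3$.
\end{lemma}

\begin{proof}
A graph of $\cU_3(0)$ is a word in the three pairs of lines. The words with exactly two runs of equal letters are two ladders joined by a line. A word with at least three runs is causal, since all three lines are present at the first vertex of the second run.

To bound the sum of these words, mark also the first vertices of the first three runs. Remove earliest and latest marked vertices as in Proposition~\ref{pro:uv}(a), at a cost $C$ each, until only the second run and one vertex on each side of it remain. The second run is a ladder of weight $O(\lambda)$. The cycle through it and the two other vertices costs
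\[
\sup_{t'\ge0,\,x'}\int(\bar G*\bar G)_t(x)\,\bar G_{t+t'}(x+x')\dd x\dd t\le C\int_0^\infty t(1+t^{-3/2})e^{-ct}\dd t\le C,
\]
where the convolution is in space-time. So the total is $O(\lambda^3)$.

In $\nu_1\partial_\nu\cU_2(0)$, a $\nu$-vertex inside the ladder gives a causal term of size $C|\nu_1|\lambda^2$, by the same integral. The $\nu$-vertices on the legs, together with $\nu_1^2\bar\psi\Cu\psi$ from $\cU_1$, complete the term with one line $\Cu$.
\end{proof}

\begin{lemma}\label{lem:second}
For $|k|\le P$ and $|\eps(k)|\ge1/P$,
\[
\big|\cL_k[S_1+S_2]-\operatorname{sgn}(\eps(k))\,n^\Bel(k)\big|\lap\lambda^3\av k^{-3}.
\]
\end{lemma}

\begin{proof}
The function $S_1$ is $\nu_1$ plus the self-contraction of $\cU_2(0)$ with $\Theta C'$. It has range $1$, and by Lemma~\ref{lem:T} it is a constant plus $O(\lambda^2\av d^{1/2})$. Together with \eqref{eq:Sp} and the gradient estimate in the proof of Lemma~\ref{lem:scale}(c), this gives
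\begin{equation}\label{eq:S1}
|S_1|\lap\lambda^2\min(d,d^{1/2})+\lambda\delta,\qquad|S_1|\lap\lambda.
\end{equation}

\medskip\noindent\emph{Step 1: Error terms.}
By \eqref{eq:time}, constants do not contribute. A causal term of exponentially weighted size $\lap\lambda^3$ contributes $\lap\lambda^31_{|k|\le1}+1/\Omega$. By Lemma~\ref{lem:three}, the rest of $S_2$ consists of graphs with two vertices $U_1^{(0)}$. At most one of the lines joining them is $\Cu$, and all other lines are $\Theta C'$. Put $\tilde C=\Cu+\Theta C'$.

With one joining line we get $S_1\tilde CS_1$. By \eqref{eq:S1} this is $\lap\lambda^3\min(d,d^{-1/2})$, and it contributes $\lap\lambda^3\av k^{-3}$. With two joining lines we get the self-contraction of $\cU_2(0)$ with $\tilde CS_1\tilde C-\Cu S_1\Cu$. By \eqref{eq:S1} this symbol has $L^1$ norm $\lap\lambda^2$, so the term is causal and of size $\lap\lambda^3$. There remain $S_1$ and the graphs with three joining lines.

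\medskip\noindent\emph{Step 2: Removing the regularizations.}
In these terms we replace sums by integrals, and $\Theta C'$ by
\[
C^\infty=(iq_0+\eps)^{-1}-(iq_0+h)^{-1}.
\]
The function $\sup_{|q'-q|\le C/\beta}|\Theta C'(q')-C^\infty(q)|$ is $O(\delta^{1/3})$ in $L^1\cap L^{3/2}(\R^4)$, since it is at most $C\min(1/d,\delta/d^2)$ near the Fermi surface. The symbols $T$ and $\Cu$ are bounded and Lipschitz. By Young's inequality, the replacement changes $\cL_k$ by $O(P\delta^{1/3})$, which is admissible.

\medskip\noindent\emph{Step 3: The main term.}
Let $u,u'$ be the momenta of the two parallel joining lines, and $k'$ that of the third. The vertices depend on the frequencies only through $Q_0$. For real $e,e'\ne0$ and $n=1,2$,
\begin{equation}\label{eq:bubble}
\int\frac{\mathrm dq_0}{2\pi}\frac1{(iq_0+e)^n\,(i(Q_0-q_0)+e')}=\frac{\operatorname{sgn}e+\operatorname{sgn}e'}{2(iQ_0+e+e')^n}.
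\end{equation}
Let $\mathcal A$ be the frequency integral of the lines $u,u'$. Let $\mathcal B$ be that of the line $k'$ and the squared propagator in $\cL_k$. Then
\[
|\mathcal A|\le\frac C{|Q_0|+|\eps(u)|+|\eps(u')|},\qquad|\mathcal B|\le\frac C{(|Q_0|+|\eps(k)|+|\eps(k')|)^2},
\]
with an additional Gaussian factor in the momentum of each line $C^\infty$. There are at least two such lines. It follows that
\[
\int|\mathcal A|\,|\mathcal B|\,\Xi\dd Q_0\dd k'\dd u\lap\av k^{-3}.
\]
Indeed, the momentum integral of $|\mathcal A|$ is at most $C\av{Q_0}^{-1}\log(2+1/|Q_0|)$. That of $|\mathcal B|$ is at most $C(|Q_0|+|\eps(k)|)^{-1}$ for $|k|\le2$, and $C(|Q_0|+|k|^2)^{-2}$ for $|k|\ge2$. By Lemma~\ref{lem:T} we may therefore replace both vertices by $g_0$. For equal spins, the direct and exchange terms then cancel. For opposite spins, each assignment of propagators gives
\begin{equation}\label{eq:AB}
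g_0^2\int\frac{\mathrm dk'\,\mathrm du}{(2\pi)^6}\int\frac{\mathrm dQ_0}{2\pi}\,\mathcal A\,\mathcal B.
\end{equation}

The term $\cL_k[S_1]$ is an integral of $-T\mathcal B$ over $k'$ and $Q_0$. For $\eps(k)<0$, replacing $T$ by $g_0-g_0^2\mathcal K_Q(0)$ costs $\lap\lambda^3$ by Lemma~\ref{lem:T}. For $\eps(k)>0$, both integrals vanish by analyticity in $\Re(iQ_0)\ge0$. Terms independent of $Q_0$ drop out, because $\int\mathcal B\dd Q_0=0$. So $S_1$ gives \eqref{eq:AB} with $\Cu$ on $u,u'$ and $C^\infty$ on $k'$.

We have now obtained five of the eight assignments of $\Cu$ and $C^\infty$ to the lines $u,u',k'$. The other three contain a loop of two retarded lines, and vanish. The sum is thus \eqref{eq:AB} with the free propagator $(iq_0+\eps)^{-1}$ on all lines. By \eqref{eq:bubble}, the integral over $Q_0$ equals
\[
\frac{\operatorname{sgn}(\eps(k))}{(\eps(k)+\eps(k')-\eps(u)-\eps(u'))^2}
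\]
on the domain of \eqref{eq:bel}, and zero elsewhere. Since $g_0^2/(2\pi)^6=(a\lambda)^2/\pi^4$, this is the claim.
\end{proof}

\end{document}
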